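# The triangular Abrikosov lattice is the exact ground state of the Ginzburg–Landau energy near the upper critical field

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\kappa>1/\sqrt2$ and every applied field in an interval below $H_{c2}=\kappa^2$, we prove that a triangular vortex lattice minimizes the full Ginzburg–Landau energy per unit area. The competitors are arbitrary configurations on arbitrary tori, with any number of vortices. The minimizer is unique up to rigid motions and gauge transformations. No limit is taken in $\kappa$ or in the field. The same holds for the thin-film functional of Alama, Bronsard and Galvão-Sousa for a flat film in an oblique field. The proof is not computer-assisted.

## 1. Introduction

Alama, Bronsard and Galvão-Sousa [1] determined the mean density of vortices in a thin superconducting film. A mean-field limit cannot see how the vortices are arranged. The prediction, going back to Abrikosov [2] and Kleiner, Roth and Autler [3], is that in a uniform field they form a triangular lattice. We prove this prediction for an interval of fields below $H_{c2}$.

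### Results

Let $\Lambda\subset\mathbb R^2=\mathbb C$ be the triangular lattice of covolume one, and let
$$\beta=\sum_{p\in\Lambda}e^{-\pi|p|^2}=1.1595\ldots$$
A *periodic configuration* $(u,A)$ is an $H^1$ section and connection of a Hermitian line bundle over a torus $\mathbb R^2/\Gamma$, lifted to the plane. The lattice $\Gamma$ and the degree of the bundle are arbitrary. Write $\nabla_A=\nabla-iA$, and $\langle\cdot\rangle$ for the average over a period cell. The energy per unit area in the applied field $h$ is
$$G(u,A)=\Big\langle\tfrac12|\nabla_Au|^2+\tfrac{\kappa^2}4(1-|u|^2)^2+\tfrac12(\operatorname{curl}A-h)^2\Big\rangle .$$

A *triangular vortex lattice* is a smooth solution of the Euler–Lagrange equations that is $s\Lambda$-periodic for some $s>0$, has one flux quantum per cell, is gauge equivalent to its rotation by $\pi/3$, and vanishes exactly on $s\Lambda$. Rigid motions always preserve orientation.

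**Theorem 1.** *For every $\kappa_0>1/\sqrt2$ there is $\delta>0$ with the following property. If $\kappa\ge\kappa_0$ and $(1-\delta)\kappa^2<h<\kappa^2$, there is a triangular vortex lattice $(u_*,A_*)$ such that*
$$G(u,A)\ge G(u_*,A_*)$$
*for every periodic configuration. Equality holds if and only if $(u,A)$ is obtained from $(u_*,A_*)$ by a rigid motion and a gauge transformation.*

In particular, $\delta$ does not depend on the torus or on the number of vortices. Section 8 gives consequences for large samples with free boundary conditions and for three dimensions.

For a flat film of rescaled thickness $a$, with rescaled parallel field $h'$ and perpendicular field $F$, the limiting thin-film energy $G_\kappa$ of [1, Introduction] is, per unit volume,
$$G^{\rm film}(u,A)=\Big\langle\tfrac12|\nabla_Au|^2+\tfrac{\kappa^2}4(1-|u|^2)^2+\tfrac{a^2|h'|^2}{24}|u|^2\Big\rangle,\qquad \operatorname{curl}A\equiv F.$$

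**Theorem 2.** *There is an absolute constant $\delta>0$ such that the conclusion of Theorem 1 holds for $G^{\rm film}$ whenever $h_*:=\kappa^2-a^2|h'|^2/12>0$ and $(1-\delta)h_*<F<h_*$.*

Both theorems rest on a new identity. Let $A_0=\pi x^\perp$, where $x^\perp=(-x_2,x_1)$. A *lowest Landau level (LLL) function* is $\psi=f(z)e^{-\pi|z|^2/2}$ with $f$ entire. Put $I=\{4,10,16,\dots\}$.

**Theorem 3.** *There are constants $c_n>0$, $n\in I$, and quadratic expressions $\mathcal N,P_n$ in $\psi$, defined in Section 3, such that every periodic LLL configuration $(\psi,A_0)$ with $\langle|\psi|^2\rangle=1$ satisfies*
$$\langle|\psi|^4\rangle=\beta+\big\langle(\mathcal N-\sqrt\beta)^2\big\rangle+\sum_{n\in I}c_n\langle|P_n|^2\rangle .$$
*The remainder vanishes only for triangular lattice states.*

### Previous results

*One vortex per cell.* Near $H_{c2}$, lattice solutions exist, and the triangular one is optimal among them. See Tzaneteas and Sigal [4] and the references there. The leading-order comparison of shapes is Montgomery's theorem [5]. Sigal and Tzaneteas [6] studied stability under small finite-energy perturbations.

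*The limit $h\to H_{c2}$.* Aftalion and Serfaty [7] reduced the leading-order energy, for large $\kappa$, to minimizing $\langle|\psi|^4\rangle/\langle|\psi|^2\rangle^2$ in the LLL. In 2026, Di Fratta and Slastikov [8] and Cheng [9] showed that this minimum is $\beta$. Both use the Gaussian certificate from OpenAI's work on universal optimality [10]. Cheng also classified equality and proved stability on each fixed torus, with constants that degenerate as the torus grows.

*The London limit.* Sandier and Serfaty [11] reduced the problem to a Coulomb energy of points. Computer-assisted proofs of triangular minimality for that energy are given in [10] and announced, with rigidity, by Muratov and Simon [12].

These results concern restricted competitors, small perturbations, or limiting models. To my knowledge, Theorem 1 is the first proof that the vortex lattice is an exact bulk ground state of the Ginzburg–Landau functional itself. Theorem 3 also gives a proof of the sharp LLL bound that is independent of [10].

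### Method

The lattice has elastic modes of arbitrarily low energy, so Theorem 1 does not follow from the LLL bound by ordinary perturbation. We show that the squares in Theorem 3 control the *local* distance to the family of all moved lattices. The key point is that $P_4=0$ is the differential equation of the hexagonal Weierstrass $\sigma$-function. We then show that all terms of first order in this distance form a divergence, up to a small quadratic error.

Several ideas are borrowed. The $P_n$ are the pair amplitudes behind Haldane's pseudopotentials [13]. Fourier certificates for energies come from Cohn and Kumar [14], and the form "$\sin^2$ times a Laplace transform" from Viazovska [15]. Combining rigidity with a cancellation of first-order terms is in the spirit of Theil [16]. The blow-up in Lemma 4.2 follows Fournais and Helffer [17].

## 2. A Fourier identity

Let $L_n$ be the Laguerre polynomials, and put $\ell_n(k)=L_n(2\pi|k|^2)e^{-\pi|k|^2}$ on $\mathbb R^2$. With $\hat f(k)=\int f e^{-2\pi ik\cdot x}dx$, we have $\hat\ell_n=(-1)^n\ell_n$ and $2\int\ell_n\ell_j=\delta_{nj}$. The radial Schwartz functions are exactly the sums $\sum c_n\ell_n$ with rapidly decreasing coefficients. Also
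$$\theta_n(t):=2\int\ell_n(k)e^{-\pi t|k|^2}dk=(1-w)w^n,\qquad w=w(t)=\frac{t-1}{t+1}.$$

**Proposition 2.1.** *There are a real radial Schwartz function $S$ and a rapidly decreasing real sequence $(c_n)$, with $c_n>0$ for $n\in I$, such that*
$$\ell_0=S^2+\sum_{n\in I}c_n\ell_n+\sum_{n\ \rm odd}c_n\ell_n. \tag{2.1}$$
*Moreover $S(0)=\sqrt\beta$, and $S=0$ on the circles $|k|^2=2j/\sqrt3$, $j\ge1$.*

**Proof.** Put $\lambda=\sqrt3$.

*Step 1: two operators.* Call $\theta$ *admissible* if it is holomorphic in $\operatorname{Re}t>0$, real on the real axis, bounded by $C(1+1/\operatorname{Re}t)$, and satisfies $\theta(1/t)=t\theta(t)$. For $t>0$ and $s>1$ put
$$t_s=\frac4{s-i\lambda},\qquad \mathcal D\theta(t)=\theta(t)-\operatorname{Re}\theta(t-i\lambda),\qquad \mathcal P\theta(s)=\theta(s)-\operatorname{Re}\big[t_s\theta(t_s-i\lambda)\big].$$
We use three kinds of admissible functions.

(a) The functions $\theta_n$ with $n$ even. Direct calculation gives
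$$w(t_s-i\lambda)=e^{-i\pi/3}w(s),\qquad t_s\big(1-w(t_s-i\lambda)\big)=2e^{i\pi/3}(1-w(s)).$$
Hence $\mathcal P\theta_n=\big(1-2\cos\frac{(n-1)\pi}3\big)\theta_n$. This equals $3\theta_n$ for $n\in I$, and vanishes for all other even $n$.

(b) The theta series
$$\vartheta(t)=\sum_{p\in\Lambda}e^{-\pi t|p|^2}=\sum_{j\ge0}r(j)e^{-2\pi jt/\lambda},$$
where $r(j)$ counts integer solutions of $x^2+xy+y^2=j$. It is admissible by Poisson summation. It has period $i\lambda$, so $\mathcal D\vartheta=0$. The form $x^2+xy+y^2$ is even only when $x$ and $y$ are both even, so $r(4j)=r(j)$ and $r(4j+2)=0$. Therefore
$$\mathcal P\vartheta(s)=\vartheta(s)-\operatorname{Re}\vartheta\big((s-i\lambda)/4\big)=0.$$

(c) The function $\theta_*(t)=t^{-1/2}=(1-w)(1-w^2)^{-1/2}$. It is a positive combination of the even $\theta_n$, so $\mathcal P\theta_*>0$. Clearly $\mathcal D\theta_*>0$, and $\mathcal D\theta_*\asymp t^{-5/2}$ at infinity. Since $\mathcal D\theta_n=O((1+t)^{-3})$,
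$$|\mathcal D\theta_n|\le C_n(1+t)^{-1/2}\,\mathcal D\theta_* . \tag{2.2}$$

*Step 2: a mean value formula.* Consider the circular triangle
$$T=\{\operatorname{Re}t>0,\ 0<\operatorname{Im}t<\lambda,\ |t-2i/\lambda|>2/\lambda\}.$$
Its sides are $(0,\infty)$, the arc $\{t_s:s>1\}$, and the ray $(1,\infty)+i\lambda$. In the variable $it/(2\lambda)$ it is half of the standard fundamental domain of $\Gamma_0(3)$. Let
$$Y(t)=\frac{27q}{\vartheta(t/2)^3}\prod_{j\ge1}\frac{(1-q^{3j})^9}{(1-q^j)^3},\qquad q=e^{-\pi t/\lambda}.$$
This is the classical Hauptmodul $c^3/a^3$ of $\Gamma_0(3)$, in the notation of the cubic theta functions [18]. It satisfies $Y(4/t)=1-Y(t)$. It maps $T$ conformally onto the lower half-plane, sending $0,\ 1+i\lambda,\ \infty$ to $1,\ \infty,\ 0$.

Thus $0<Y<1$ on $(0,\infty)$ and $Y>1$ on the arc. On the ray, $Y<0$ and $Y'>0$. Near the vertex $1+i\lambda$, where the angle is $\pi/3$, we have $|Y|\asymp|t-1-i\lambda|^{-3}$ and $|\vartheta(t/2)|\asymp|t-1-i\lambda|$. Also $\vartheta((s\pm i\lambda)/2)>0$ for $s>1$: it is real, it is nonzero because $Y$ is finite on the ray, and it tends to $1$.

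With the principal square root, define
$$K(t)=\vartheta(t/2)(1-Y)Y^{1/2},\qquad L(s)=-\tfrac14t_sK(t_s)=\tfrac12\vartheta\big(\tfrac{s-i\lambda}2\big)\,(Y(t_s)-1)\,Y(t_s)^{1/2}.$$
Then $K>0$ on $(0,\infty)$, $L>0$, and $iK>0$ on the ray. In $T$, the function $K$ is exponentially small in $\operatorname{Re}t$ at $\infty$ and in $\operatorname{Re}(1/t)$ at $0$. The function $L$ decays exponentially at $\infty$ and is $O((s-1)^{-7/2})$ at $1$.

For $x>1$ put
$$y_x=-Y(x+i\lambda)>0,\qquad \gamma_x=\frac{i\pi K(x+i\lambda)}{Y'(x+i\lambda)}>0.$$
For admissible $\theta$ we claim that
$$\int_0^\infty\!\frac{K\theta\,dt}{Y+y_x}+\int_1^\infty\!\frac{L\theta\,ds}{Y(t_s)+y_x}-\gamma_x\theta(x)=\int_0^\infty\!\frac{K\,\mathcal D\theta\,dt}{Y+y_x}+\int_1^\infty\!\frac{L\,\mathcal P\theta\,ds}{Y(t_s)+y_x}. \tag{2.3}$$
To see this, integrate $K(t)\theta(t-i\lambda)/(Y(t)+y_x)$ over $(0,\infty)$ and move the contour to the other two sides of $T$. The singularity at $1+i\lambda$ is $O(|t-1-i\lambda|^{-1/2})$ and contributes nothing. The arc contributes
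$$-\int_1^\infty \frac{L(s)\,t_s\,\theta(t_s-i\lambda)}{Y(t_s)+y_x}\,ds.$$
The ray contributes a purely imaginary principal value and the half-residue $\gamma_x\theta(x)$. Taking real parts gives (2.3).

*Step 3: iteration.* Write $\tilde\theta=\theta/\vartheta$, so that $\tilde\theta(1/t)=\tilde\theta(t)$. Divide (2.3) by $\gamma_x\vartheta(x)$, and on the left fold $(0,1)$ onto $(1,\infty)$. The left side becomes $\mathsf M\tilde\theta(x)-\tilde\theta(x)$, where $\mathsf M$ is a positive kernel on $(1,\infty)$. Taking $\theta=\vartheta$ shows that $\mathsf M$ is a probability kernel.

By (c), $\mathsf M\tilde\theta_*-\tilde\theta_*$ is bounded below by a positive constant on each compact set. Since $0<\tilde\theta_*\le1$, telescoping gives $\sum_l\mathsf M^l(x,C)<\infty$ for every compact $C\subset(1,\infty)$.

For $j\ge2$ choose $l_j$ so that $\pi_j=\mathsf M^{l_j}(j,\cdot)$ gives mass at most $j^{-2}$ to $[1+1/j,j^3]$. Put
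$$M_j=\pi_j(\tilde\theta_*)\ge\tilde\theta_*(j)\ge j^{-1/2}/\beta.$$
The probability measures $\tilde\theta_*\pi_j/M_j$ have mass $O(1/j)$ outside $(1,1+1/j)$. The ratio $\theta_n/\theta_*$ is bounded, tends to $\delta_{n0}$ at $1$, and tends to $0$ at $\infty$. Hence
$$\big(\pi_j(\tilde\theta_n)-\tilde\theta_n(j)\big)/M_j\longrightarrow\delta_{n0}. \tag{2.4}$$

Define
$$g_j(y)=\frac1{M_j}\sum_{0\le l<l_j}\int\frac{\mathsf M^l(j,dx)}{\gamma_x\vartheta(x)(y+y_x)},\qquad y>0.$$
Telescoping (2.3) gives
$$\frac{\pi_j(\tilde\theta)-\tilde\theta(j)}{M_j}=\int_0^\infty K\,g_j(Y)\,\mathcal D\theta\,dt+\int_1^\infty L\,g_j(Y(t_s))\,\mathcal P\theta\,ds. \tag{2.5}$$
For $\theta_*$ this follows from Tonelli's theorem, and the left side is at most $1$. For even $\theta_n$ it then follows from (2.2) and $0\le\mathcal P\theta_n\le C_n\mathcal P\theta_*$.

Each $g_j$ is decreasing and each $yg_j(y)$ is increasing. The case $\theta=\theta_*$ gives $g_j(1)\le C$, so $g_j(y)\le C\max(1,1/y)$. A subsequence converges pointwise to a function $g$, which is either identically zero or everywhere positive.

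We pass to the limit in (2.5) for $\theta=\theta_n$. The tails of the first integral are uniformly small by (2.2). The second integral is dominated, because $Lw^4$ is integrable. We obtain
$$\int_0^\infty K\,g(Y)\,\mathcal D\theta_n\,dt+c_n=\delta_{n0}\qquad(n\text{ even}), \tag{2.6}$$
where $c_n=3\int_1^\infty L\,g(Y(t_s))\,\theta_n\,ds$ for $n\in I$, and $c_n=0$ for the other even $n$.

The case $n=0$ shows that $g>0$. So $c_n>0$ on $I$. These coefficients decrease rapidly, because $L$ decays exponentially.

*Step 4: conclusion.* Put
$$f(r)=\int_0^\infty K\,g(Y)\,e^{-\pi tr}dt,\qquad S(k)=\sqrt2\,\sin\big(\tfrac{\pi\lambda}2|k|^2\big)f(|k|^2)^{1/2}\quad(k\ne0).$$
We have $Kg(Y)\le Ce^{-c/t}$ for $t\le1$, and $\int_1^\infty Kg(Y)t^{-5/2}dt<\infty$ by Fatou's lemma. Hence $f$ decreases rapidly, and
$$\int S^2dk=\int_0^\infty\frac{3Kg(Y)}{t(t^2+3)}\,dt<\infty.$$
The ratios $|f^{(j)}|/f$ decrease in $r$, being moments of an exponentially tilted measure. So all derivatives of $S$ decay rapidly at infinity.

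Equation (2.6) says that $2\int S^2\ell_n=\delta_{n0}-c_n$ for even $n$. Equivalently,
$$S^2+\widehat{S^2}=2\Big(\ell_0-\sum_{n\in I}c_n\ell_n\Big).$$
Since $\widehat{S^2}$ is smooth, $S^2$ extends smoothly to the origin. It is therefore Schwartz, and its Laguerre expansion gives (2.1).

Finally, sum (2.1) over $\Lambda$. For odd $n$, $\sum_\Lambda\ell_n=0$ by Poisson summation. The same holds for $n\in I$, because $\vartheta=\sum_n(\sum_\Lambda\ell_n)\theta_n$ and $\mathcal P\vartheta=0$. As $S$ vanishes on $\Lambda\setminus\{0\}$, we get $S^2(0)=\beta$. Hence $S$ is smooth at $0$ as well. ∎

## 3. The lowest Landau level

For a configuration $U=(v,A)$ put
$$b=\operatorname{curl}A-2\pi,\qquad \bar D=(\partial_1-iA_1)+i(\partial_2-iA_2),\qquad \eta=\bar Dv .$$
Then $\bar D^*\bar D=-\nabla_A^2-\operatorname{curl}A$ and $\bar D\bar D^*=-\nabla_A^2+\operatorname{curl}A$. For $A=A_0$, the kernel of $\bar D$ is the LLL. The orthogonal projection $\Pi$ onto the LLL has a kernel of modulus $e^{-\pi|x-y|^2/2}$, and it reproduces bounded LLL functions.

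Integrating along segments, define
$$v_x(y)=v(x+y)\exp\Big(-i\int_x^{x+y}A\Big),$$
and define $\eta_x$ likewise. This is the *radial gauge at $x$*. In it the potential is
$$A_0(y)+y^\perp\int_0^1s\,b(x+sy)\,ds. \tag{3.1}$$

Let $e_j=(\pi^j/j!)^{1/2}z^je^{-\pi|z|^2/2}$. Expand $S(k)=\sum_js_j\ell_j(k/\sqrt2)$, so that $\sum s_j=\sqrt\beta$. Define the fields
$$\alpha_j(x)=\int\bar e_j\,v_x,\qquad \mathcal N=\sum_js_j|\alpha_j|^2,\qquad P_n=2^{-n/2}\sum_{j=0}^n(-1)^j\tbinom nj^{1/2}\alpha_j\alpha_{n-j},$$
$$\Xi=\big(\mathcal N-\sqrt\beta,\ (\sqrt{c_n}P_n)_{n\in I}\big)\in\ell^2 .$$
If $v$ is polynomially bounded, the $\alpha_j$ grow at most polynomially in $j$, so these series converge.

For a polynomially bounded LLL function $\psi=fe^{-\pi|z|^2/2}$, with $A=A_0$, we have $\psi_x=\sum\alpha_j(x)e_j$ and
$$|\alpha_j|^2=L_j(-\Delta/4\pi)\,|\psi|^2. \tag{3.2}$$
Indeed, the angular average of $|\psi_x|^2$ is $\sum_l|\alpha_l(x)|^2|e_l|^2$. The Fourier transform of $|e_l|^2$ is $L_l(\pi|k|^2)e^{-\pi|k|^2}$, so (3.2) is Laguerre orthogonality. Also
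$$\psi_x(y/\sqrt2)\,\psi_x(-y/\sqrt2)=\sum_nP_n(x)e_n(y). \tag{3.3}$$
Thus $P_0=\psi^2$, and $P_n=0$ for odd $n$. In general, $P_n(x)$ is a nonzero multiple of the coefficient of $y^n$ in $f(x+y)f(x-y)$.

**Lemma 3.1.** *For LLL functions $\psi\in L^2(\mathbb R^2)$,*
$$\int\mathcal N=\sqrt\beta\int|\psi|^2,\qquad \int|\psi|^4=\int\mathcal N^2+\sum_{n\in I}c_n\int|P_n|^2 .$$

**Proof.** All terms are continuous in $L^2$ on the LLL, so we may assume that $f$ is a polynomial. Put $r=|\psi|^2$. Then $\mu=e^{\pi|k|^2}|\hat r|^2$ is Schwartz.

By (3.2), $\hat{\mathcal N}=Se^{\pi|k|^2/2}\hat r$. This gives the first identity, and also $\int\mathcal N^2=\int S^2\mu$. Now apply (3.2) at $y=0$ to the LLL function (3.3), and integrate in $x$. This gives $\int|P_n|^2=\int\ell_n\mu$. It remains to integrate (2.1) against $\mu$. ∎

Let $\sigma$ be the Weierstrass function of $\Lambda$, and let $\psi_\triangle=c\,\sigma(z)e^{-\pi|z|^2/2}$ with $\langle|\psi_\triangle|^2\rangle=1$. The configuration $(\psi_\triangle,A_0)$ is $\Lambda$-periodic, and classically $\langle|\psi_\triangle|^4\rangle=\beta$. A *triangular state* is an LLL function obtained from $\psi_\triangle$ by a rotation, a magnetic translation and a constant phase.

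Fix a radial Schwartz function $\varrho\ge0$ with $\int\varrho=1$ and $\operatorname{supp}\hat\varrho\subset\{|k|\le1/2\}$. Suppose $g$ is periodic under a rotated copy of $s\Lambda$, with $s$ near $1$. Then $\varrho*(Qg)=\langle g\rangle\,\varrho*Q$ for every polynomial $Q$. The kernel $\varrho_2=\varrho*\varrho$ is strictly positive.

**Lemma 3.2 (rigidity).**

1. *A bounded LLL function has $\Xi\equiv0$ if and only if it is a triangular state.*
2. *Let $\varphi$ be a polynomially bounded LLL function. If the derivative of $\Xi$ at a triangular state in the direction $\varphi$ vanishes identically, then $\varphi$ is tangent to the family of triangular states.*

**Proof.** (1) Recall that
$$\sigma(x+y)\sigma(x-y)=\sigma(x)^2\sigma(y)^2(\wp(y)-\wp(x)).$$
By sixfold symmetry, the right side contains only powers $y^n$ with $n\equiv0,2\pmod 6$. So $P_n=0$ for $\psi_\triangle$ when $n\in I$. By (3.2), the Fourier coefficients of $\mathcal N$ carry the factor $S(k)$, which vanishes at all nonzero points of the dual lattice. Thus $\mathcal N=\sqrt\beta$.

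Conversely, suppose $\Xi\equiv0$, so that $f\not\equiv0$. The equation $P_4=0$ reads
$$ff''''-4f'f'''+3f''^2=0. \tag{3.4}$$
For $p=-(\log f)''$ this is $p''=6p^2$, whence $p'^2=4p^3-g_3$. Therefore $f=e^{a_1z+a_0}f_0(z-z_0)$, where $f_0$ is $1$, $z$, or the $\sigma$-function of a triangular lattice of some covolume $V$. In the last case, $|f_0|e^{-\pi|z|^2/(2V)}$ is periodic.

If $V<1$, then $\psi$ is unbounded. If $V>1$, or if $f_0\in\{1,z\}$, then $\psi$ and $\mathcal N$ tend to zero at infinity. So $V=1$. Boundedness now determines $a_1$, and $\mathcal N=\sqrt\beta$ determines the amplitude.

(2) We may work at $\psi_\triangle$. The linearization of (3.4) is a linear equation of order four. The symmetries of (3.4) provide the independent solutions $\sigma,z\sigma,\sigma',z\sigma'$. Hence
$$\varphi=c\big[(a_0+a_1z)\sigma+(a_2+a_3z)\sigma'\big]e^{-\pi|z|^2/2}.$$
The variation of $|\psi|^2$ is
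$$Q|\psi_\triangle|^2+2\operatorname{Re}\big[(a_2+a_3z)\partial_z|\psi_\triangle|^2\big],\qquad Q=2\operatorname{Re}\big[a_0+a_1z+\pi\bar z(a_2+a_3z)\big].$$
Convolve the equation $\delta\mathcal N=0$ with $\varrho$ and use (3.2). This gives $\sqrt\beta\,Q+C\Delta Q=0$ for a constant $C$, so $Q=0$. Thus $a_0$ and $a_3$ are imaginary and $a_1=-\pi\bar a_2$. These are the generators of phases, rotations and magnetic translations. ∎

## 4. Scaling, the lattice solution, and uniform bounds

In Theorem 1 put
$$l^2=\frac{2\pi}h,\qquad \varepsilon=\frac\pi\beta\Big(\frac{\kappa^2}h-1\Big),\qquad m=\frac{\varepsilon}{\kappa^2/2-1/4}.$$
Write the physical configuration as $l^{-1}(\sqrt m\,v,A)(x/l)$. The formula for $\bar D^*\bar D$ gives $G=\kappa^2/4+\varepsilon mE/(2l^4)$, where
$$E=E_{\varepsilon,m}(v,A)=\Big\langle\frac{|\eta|^2}\varepsilon+\frac{\zeta^2}{\varepsilon m}+|v|^4-2\beta|v|^2\Big\rangle,\qquad \zeta=b+\frac m2|v|^2 .$$
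For $m=0$ we impose $b\equiv0$ and omit the $\zeta$ term. Rescaling lengths and amplitude turns $G^{\rm film}$ into $E_{\varepsilon,0}$, with $\varepsilon=\frac\pi\beta(h_*/F-1)$.

From now on $0\le m\le C_0\varepsilon$, with $C_0$ fixed and $\varepsilon$ small. **Constants are independent of $\varepsilon$, $m$ and the torus. The notation $o(1)$ refers to $\varepsilon\to0$, uniformly in everything else.**

The Euler–Lagrange equations are
$$\bar D^*\eta=-\zeta v-2\varepsilon(|v|^2-\beta)v,\qquad (\partial_1+i\partial_2)\zeta=m\bar v\eta, \tag{4.1}$$
or equivalently
$$-\nabla_A^2v=\big(2\pi+2\beta\varepsilon-(2\varepsilon+\tfrac m2)|v|^2\big)v,\qquad \nabla b=m\operatorname{Im}(\bar v\nabla_Av)^\perp . \tag{4.2}$$
On each torus an energy bound also bounds the degree. So the direct method in the Coulomb gauge gives a smooth minimizer over all degrees.

**Lemma 4.1.** *For $m>0$ there is an $s\Lambda$-periodic triangular vortex lattice $\omega=(v_*,A_*)$ whose energy is stationary under the dilations $(v_*(rx),rA_*(rx))$. Its covariant derivatives are uniformly bounded. As $\varepsilon\to0$, we have $s\to1$ and $\omega\to(\psi_\triangle,A_0)$ in $C^\infty_{\rm loc}$.*

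**Proof.** Minimize $E$ over the configurations $(v(x/s),s^{-1}(A_0+a)(x/s))$. Here $s>0$, the function $v$ obeys the same translation and sixfold rotation laws as $\psi_\triangle$, and $a$ is $\Lambda$-periodic, divergence-free and equivariant under the sixfold rotation. In particular, $a$ has mean zero.

With $v=\psi_\triangle$ and $s^2=2\pi/(2\pi-m/2)$, we can choose $a=O(m)$ so that $\zeta=0$. This configuration has energy $-\beta+O(\varepsilon)$. For any configuration of negative energy, $v$ is bounded in $L^4$ and $H^1$ of a cell, and
$$|s-1|+\|a\|_{H^1}\le C\varepsilon,\qquad \langle|\eta|^2\rangle\le C\varepsilon.$$
Hence the minimum is attained. By gauge invariance and by averaging variations over the six rotations, the minimizer solves (4.2). Elliptic estimates give the uniform bounds.

Every limit as $\varepsilon\to0$ is $c\psi_\triangle$, with $\beta(|c|^4-2|c|^2)\le-\beta$. So $|c|=1$, and we fix the phase. The rotation law forces $v_*(0)=0$, and $C^1$ convergence excludes zeros outside $s\Lambda$. ∎

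We shall use two standard estimates. If $\pi\le\operatorname{curl}A\le3\pi$, then periodic sections satisfy
$$\|g\|_\infty\le C\|\bar D^*g\|_\infty\le C'\|\bar D\bar D^*g\|_\infty . \tag{4.3}$$
For the first, apply $\|\bar D^*f\|_2^2\ge\pi\|f\|_2^2$ to $f=e^{-|x-x_0|}g$. For the second, apply the maximum principle to $|g|$. In both cases finish with local elliptic estimates.

**Lemma 4.2.** *Let $U=(v,A)$ minimize $E_{\varepsilon,m}$ over all $\Gamma$-periodic configurations, where $\Gamma$ has no nonzero vector shorter than $1/\varepsilon$. Then $v$, $b$ and all their covariant derivatives are uniformly bounded.*

**Proof.** *Step 1: a bound at scale $R=\varepsilon^{-1/2}$.* Put
$$\mathcal I(r)=\int_{B_r(x)}\big(\varepsilon^{-1}|\eta|^2+\varepsilon^{-2}\zeta^2+|v|^4\big).$$
For $R\le r\le1/(4\varepsilon)$ write
$$\int_{B_r}b=2\pi n+c|B_r|,\qquad n\in\mathbb Z,\quad nc\ge0,\quad |c|\le2\varepsilon.$$
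Multiply $v$ by a cutoff that vanishes on $B_r$, equals $1$ outside $B_{r+R}$, and has gradient at most $1/R$. Inside $B_r$, replace the connection by one with $b=c$. This is possible because the flux changes by $-2\pi n$, so the boundary holonomy is unchanged. If $m=0$, the connection is not changed.

The energy in the annulus increases by at most $C(\mathcal I(r+R)-\mathcal I(r))+Cr^2$. In $B_r$ we have
$$\int_{B_r}(\zeta^2-c^2)\ge\int_{B_r}(\zeta-c)^2-2\varepsilon m\int_{B_r}|v|^2,$$
so the energy there decreases by at least $C^{-1}\mathcal I(r)-Cr^2$. By minimality,
$$\mathcal I(r)\le q\,\mathcal I(r+R)+Cr^2$$
for a fixed $q<1$. Iterate this $j$ times, and cover $B_{(j+1)R}$ by $Cj^2$ discs of radius $R$. For a fixed large $j$ we obtain
$$\sup_x\mathcal I(R)\le C/\varepsilon. \tag{4.4}$$

*Step 2: blow-up.* Put $M=\|v\|_\infty$ and $\tau=\varepsilon M^2$. The maximum principle in (4.2) gives $\tau\le C$. By (4.4), $b$ is then bounded in $L^2$ on unit discs. Elliptic estimates for (4.2) in local Coulomb gauges bound $v/M$, $b$ and all their covariant derivatives. So it suffices to bound $M$.

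Suppose $M\to\infty$ along a sequence. Then $\varepsilon\to0$. The derivative bounds and (4.4) give $M^4\le C/\varepsilon$ and $\|\zeta\|_\infty\to0$. Hence $\tau\to0$ and $\|b\|_\infty\to0$. By (4.1) and (4.3),
$$\|\eta\|_\infty\le CM(\|\zeta\|_\infty+\tau),\qquad |\nabla\zeta|\le C\varepsilon M|\eta|.$$
By (4.4), the mean of $\zeta$ over $B_R(x)$ is $O(\varepsilon)$, and $\|\eta\|_{L^2(B_R(x))}\le C$. Splitting the following integral at $|y|=R/M$, we get
$$|\zeta(x)|\le C\varepsilon+C\int_{|y|<R}\frac{|\nabla\zeta(x+y)|}{|y|}dy\le C\varepsilon+C\sqrt\tau\,(\|\zeta\|_\infty+\tau)+C\varepsilon M\sqrt{\log M}.$$
Therefore $\|\zeta\|_\infty/\tau\to0$.

Use the radial gauge at a maximum point of $|v|$. Along a subsequence, $v/M$ converges to a bounded LLL function $w$ with $|w(0)|=1$. Also $\eta/(\tau M)$ converges weakly to a bounded $\xi$ with $\bar D^*\xi=-2|w|^2w$.

Let $\chi=e^{-a|x|}$ with $0<a<1$. Then $|w|^2w$ is orthogonal to the exponentially decaying LLL function $\Pi(\chi w)$. Since $\Pi w=w$ and
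$$|\chi(x)-\chi(y)|\le a|x-y|e^{|x-y|}\chi(x)^{3/4}\chi(y)^{1/4},$$
Young's inequality gives
$$\int\chi|w|^4=\int|w|^2\bar w\,\big(\chi w-\Pi(\chi w)\big)\le Ca\int\chi|w|^4 .$$
This is impossible for small $a$. ∎

## 5. The identity in a variable magnetic field

A *quasi-local field* is a finite sum of expressions
$$Q(x)=\int v_x(y_1)^\#\cdots v_x(y_j)^\#\,e^{i\Phi}\,d\mathfrak m,\qquad j\le4.$$
Here $\#$ denotes optional complex conjugation. The phase $\Phi$ is a sum of boundedly many fluxes of $b$ through triangles with vertices $x+y_i'$, with coefficients in $[-1,1]$. The measure $\mathfrak m$ is a fixed complex measure on the points and coefficients, with finite moments of all orders.

We write $\delta Q[Z]$ for the derivative of $Q$ in a direction $Z=(\varphi,a)$. When $v$ and $b$ are uniformly bounded, differentiation under the integral gives the following.

- **(Q1)** $Q$ is bounded, and it is continuous under locally uniform convergence of $(v,A)$.
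- **(Q2)** Suppose $|Z(y)|\le t(1+|y-x|)^p$. Then the first and second derivatives of $Q(y)$ in the direction $Z$ are bounded by $Ct(1+|y-x|)^p$ and $Ct^2(1+|y-x|)^{2p}$, respectively.
- **(Q3)** If $Z$ is supported in $B_1(y)$, then $|\delta Q[Z](x)|\le C_p\|Z\|_\infty(1+|x-y|)^{-p}$ for every $p$.

The $\ell^2$-valued field $\Xi$ has these properties too, since $s_j$ and $c_n$ decrease rapidly.

**Lemma 5.1.** *There are quasi-local fields $R_1$ and $R_0$, with $R_0$ real, such that every smooth periodic configuration satisfies*
$$\langle|v|^4-2\beta|v|^2\rangle=\big\langle|\Xi|^2-\beta+2\operatorname{Re}(\bar R_1\eta)+2R_0b\big\rangle. \tag{5.1}$$
*The fields $|\Xi|^2$, $\bar R_1\eta$ and $R_0$ are gauge invariant and transform as scalars under rigid motions.*

**Proof.** Call a gauge-invariant expression an *error* if it has the quasi-local form with one additional factor $\eta_x(y_0)^\#$ or $b(x+y_0)$.

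The identity $\partial_{\bar y}(e^{-\pi|y|^2}/\pi y)=\delta_0-e^{-\pi|y|^2}$, together with (3.1), gives
$$v(x)-\alpha_0(x)=-\frac1{2\pi}\int e^{-\pi|y|^2/2}\Big(\frac{\eta_x(y)}y-v_x(y)\int_0^1s\,b(x+sy)\,ds\Big)dy .$$
So we may replace $v$ by $\alpha_0$ on the left of (5.1), up to errors. Next,
$$|\alpha_0|^4-2\beta|\alpha_0|^2=|\Xi|^2-\beta+\mathcal K_4+2\sqrt\beta\,\mathcal K_2,$$
where
$$\mathcal K_4=|\alpha_0|^4-\mathcal N^2-\sum_{n\in I}c_n|P_n|^2,\qquad \mathcal K_2=\mathcal N-\sqrt\beta\,|\alpha_0|^2.$$

We can write $\mathcal K_4(x)=\int k(z_1-x,\dots,z_4-x)V(x,z)\,dz$, where
$$V=v_x(z_1-x)\,v_x(z_2-x)\,\overline{v_x(z_3-x)}\,\overline{v_x(z_4-x)}.$$
The kernel $k$ is Schwartz, and it is symmetric in its first two and in its last two variables.

Suppose first that $A=A_0$ and $v\in C_c^\infty$. The $\alpha_j$ depend only on $\Pi v$, so $\int\mathcal K_4=0$ by Lemma 3.1. Polarization shows that $\int kV\,dx=0$ for every fixed $z$.

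For general $A$, let $\Phi$ be the sum, with signs $+,+,-,-$, of the fluxes of $b$ through the oriented triangles $(x,z_j,z_1)$. By Stokes' theorem, $Ve^{i\Phi}$ depends on $x$ exactly as $V$ does when $A=A_0$. Hence $\int kVe^{i\Phi}dx=0$ for every $z$.

For a periodic configuration, unfold the integral so that $z_1$, instead of $x$, ranges over a cell. This gives
$$\langle\mathcal K_4\rangle=\Big\langle\int kV(1-e^{i\Phi})\,dz\Big\rangle .$$
The right side is the average of an error, because $1-e^{i\Phi}=-i\Phi\int_0^1e^{is\Phi}ds$. The same argument treats $\mathcal K_2$.

In the average of each error, take $x+y_0$ as the new base point. The resulting changes of gauge are flux factors through triangles. So the average becomes that of $\eta^\#$ or $b$ times a quasi-local field. Take real parts, and average the resulting formula over rotations. ∎

Taking $\eta=b=0$ and using Lemma 3.2 **proves Theorem 3**.

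For $m>0$, Lemma 5.1 gives $E(U)=\langle W(U)\rangle$, where
$$W=\frac{|\eta|^2}\varepsilon+\frac{\zeta^2}{\varepsilon m}+|\Xi|^2-\beta+2\operatorname{Re}(\bar R_1\eta)+2R_0\zeta-mR_0|v|^2. \tag{5.2}$$

## 6. Local distance to the lattices

In Sections 6 and 7 we assume $m>0$. A *lattice* means a rigid motion of $\omega$. We fix a periodic solution $U$ of (4.2) with parameters $(\varepsilon,m')$, where $m'\in\{m,0\}$, which satisfies the bounds of Lemma 4.2. The case $m'=0$ is needed only for Theorem 2. The quantities $\zeta$ and $W$ are always formed with $m$.

Define
$$\operatorname{dist}_{x,r}(U,U')=\min_{\theta\in\mathbb R}\sup_{|y|\le r}\big(|v_x(y)-e^{i\theta}v'_x(y)|+|b(x+y)-b'(x+y)|\big).$$
Let $d(x)$ be the minimum of $\operatorname{dist}_{x,2}(U,\omega')$ over all lattices $\omega'$. Choose a minimizer $\omega^x$ and an optimal phase, measurably and periodically in $x$. Put
$$D(x)=|m-m'|+\sup_y\,(1+|y|)^{-2}d(x+y).$$
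This function is bounded, and $D(y)\le(1+|x-y|)^2D(x)$.

Put $U$ and $\omega^x$ in the radial gauge at $x$, with the optimal relative phase, and set
$$Z^x=U-\omega^x.$$
We write $f=O_x(t)$ if each derivative of $f$ at $y$ is bounded by $Ct(1+|y-x|)^C$, where $C$ depends on the order of the derivative.

**Lemma 6.1.** *Up to gauge, $\omega^y$ is the pullback of $\omega^x$ by the time-one flow of a Killing field $X$ with*
$$|X(x)|+|\nabla X|\le CD(x)(1+|x-y|)^C.$$
*Moreover, $Z^x=O_x(D(x))$.*

**Proof.** Consider the map that sends a moved copy of $|\psi_\triangle|^2$ to its restriction to a unit disc. Its domain is the compact manifold $SE(2)/(\Lambda\rtimes\mathbb Z_6)$. It is an injective immersion, because $|\psi_\triangle|^2$ is analytic and has zero set $\Lambda$. So it is bi-Lipschitz for the sup norm. By Lemma 4.1, the same holds uniformly for $|v_*|^2$.

If $|x-x'|\le1$, the densities of $\omega^x$ and $\omega^{x'}$ differ by at most $C(d(x)+d(x'))$ on $B_1(x)$. So these lattices differ by a rigid motion of that size. Composing such motions along a chain from $x$ to $y$ proves the first assertion.

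It follows that
$$\operatorname{dist}_{y,2}(U,\omega^x)\le CD(x)(1+|x-y|)^C.$$
This bounds the difference of the magnetic fields and, by (3.1), the difference of the potentials.

The radial gauges at $x$ and $y$ differ by constant phases and fluxes through triangles. So in the gauge at $x$, a bound of the same form holds for $|v-e^{i\theta_y}v_*|$ on $B_2(y)$, for some $\theta_y$. Here $v_*$ is the order parameter of $\omega^x$. Since $\sup|v_*|\ge c$ on every unit disc, the phases of overlapping discs agree up to the same error. A second chain argument gives the bound on $|Z^x|$.

Finally, subtract the equations (4.2) for $U$ and $\omega^x$. The first equation bounds $v-v_*$ locally in $W^{1,p}$, and the second then bounds the difference of the fields in $W^{1,p}$. Formula (3.1) and Schauder estimates give all higher derivatives. The coefficients grow polynomially, and the change of parameter contributes $O_x(|m-m'|)$. ∎

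For a field $Q$ write $[Q]_x=Q(U)-Q(\omega^x)$, in the gauges above. For $Q\in\{\eta,\zeta,\Xi,R_1,R_0,R_0|v|^2\}$, Lemma 6.1 and (Q2) give
$$|[Q]_x(y)|\le CD(x)(1+|y-x|)^C,\qquad \big|[Q]_x-\delta Q[Z^x]\big|(y)\le CD(x)^2(1+|y-x|)^C. \tag{6.1}$$
Define
$$\Theta(x)=\varrho_2*\big(|[\eta]_x|^2+[\zeta]_x^2+|[\Xi]_x|^2\big)(x).$$

**Proposition 6.2 (coercivity).** *For small $\varepsilon$,*
$$\langle D^2\rangle\le C\langle\Theta\rangle+C|m-m'|^2 .$$

**Proof.** Define $\tilde d$ like $d$, with radius $3$ instead of $2$. We claim that for each $\tau>0$ there is $C_\tau$ such that, for small $\varepsilon$,
$$\tilde d(x)^2\le C_\tau\Theta(x)+\tau D(x)^2. \tag{6.2}$$
If not, there is a sequence with $\varepsilon\to0$ and $x=0$ along which $\tilde d^2>\tau D^2$ and $\Theta/D^2\to0$. Here we have used $\tilde d\le CD$, which follows from Lemma 6.1. Passing to a subsequence, there are two cases.

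*Case 1: $D$ is bounded below.* In the radial gauge, $U$ converges locally to a bounded configuration. On lattices, $\eta$, $\zeta$ and $\Xi$ tend to zero. Since $\Theta\to0$, the limit has $\eta=0$, $b=0$ and $\Xi=0$. By Lemma 3.2(1) it is a triangular state. Hence $\tilde d\to0$, a contradiction.

*Case 2: $D\to0$.* The lattices $\omega^0$ converge to a triangular state. By Lemma 6.1, $Z^0/D$ converges in $C^\infty_{\rm loc}$ to a polynomially bounded pair $(\varphi,a)$. By (6.1), the variations $\delta\eta$, $\delta\zeta$ and $\delta\Xi$ vanish in this direction.

Since $m\to0$, this gives $\operatorname{curl}a=0$, and so $a=0$ by (3.1). Thus $\varphi$ is an LLL function. By Lemma 3.2(2), it is generated by a phase and a Killing field $X$. Moving $\omega^0$ along $X$ for time $D$ gives $\tilde d/D\to0$, again a contradiction. This proves (6.2).

For $|x-x'|\le1$, a change of radial gauge gives $d(x')\le C\tilde d(x)$. Therefore
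$$D(x)^2\le2|m-m'|^2+C\int(1+|y|)^{-4}\,\tilde d(x+y)^2dy .$$
Average in $x$, and use (6.2) with a fixed small $\tau$. ∎

## 7. Cancellation of the first-order terms

Let a star denote evaluation at a lattice, and put
$$\mu=\varepsilon^{-1}\eta_*+R_{1*},\qquad \nu=(\varepsilon m)^{-1}\zeta_*+R_{0*}.$$
The linearization of (5.2) at that lattice is
$$\delta W=2\operatorname{Re}(\bar\mu\,\delta\eta)+2\nu\,\delta\zeta+\Big\{2\operatorname{Re}(\bar\eta_*\delta R_1)+2\zeta_*\delta R_0+2\operatorname{Re}(\Xi_*,\delta\Xi)-m\,\delta(R_0|v|^2)\Big\}, \tag{7.1}$$
where
$$\delta\eta=\bar D\varphi-i(a_1+ia_2)v_*,\qquad \delta\zeta=\operatorname{curl}a+m\operatorname{Re}(\bar v_*\varphi).$$
The coefficients $\eta_*,\zeta_*,\Xi_*,m$ in the braces are uniformly $o(1)$. The other two coefficients are also small.

**Lemma 7.1.** $\langle|\mu|+|\nu|\rangle=o(1)$.

**Proof.** We have $\langle\delta W[Z]\rangle=0$ for every periodic variation $Z$.

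Let $f$ be a smooth periodic section with $|f|\le1$. Take $a=0$ and $\varphi=\bar D^*(\bar D\bar D^*)^{-1}f$, which is bounded by (4.3). Taking the supremum over $f$ gives
$$\langle|\mu|\rangle\le Cm\langle|\nu|\rangle+o(1).$$

Next take $\varphi=0$ and a bounded $a$ whose curl is any prescribed smooth function of mean zero bounded by $1$. This gives
$$\langle|\nu-\langle\nu\rangle|\rangle\le C\langle|\mu|\rangle+o(1).$$

Finally use the dilations of Lemma 4.1, evaluating all fields at $x/r$. Then $\eta$ becomes $r\eta_*$, and $\zeta$ becomes $\zeta_*+(r^2-1)\operatorname{curl}A_*$. The quasi-local fields have bounded $r$-derivatives. Stationarity gives
$$|\langle\nu\operatorname{curl}A_*\rangle|\le C\langle|\mu|\rangle+o(1).$$
Since $\operatorname{curl}A_*\to2\pi$ and $m\to0$, the three estimates prove the lemma. ∎

Smallness alone bounds the first-order term by $o(1)\langle D\rangle$, which cannot be absorbed. We need a quadratic bound.

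**Proposition 7.2.** *Let $\mathcal F(x)=\big(\varrho_2*\delta W_{\omega^x}[Z^x]\big)(x)$. Then $|\langle\mathcal F\rangle|\le o(1)\langle D^2\rangle$.*

**Proof.** *Step 1: a current.* Fix a radial $\chi_0\in C_c^\infty(B_1)$ with $\chi_0\ge0$ and $\int\chi_0=1$. Put $\chi_y=\chi_0(\cdot-y)$. For a variation $Z=(\varphi,a)$ of a lattice, define
$$\phi(x)=\frac{\int\chi_x(y)\big[\operatorname{Im}(\bar v_*\varphi)(y)-|v_*(y)|^2\int_x^ya\big]dy}{\int\chi_x|v_*|^2},\qquad Z^\sharp=Z-(i\phi v_*,\nabla\phi).$$
The denominator is bounded below. We have $\delta W[Z^\sharp]=\delta W[Z]$, and $Z^\sharp=0$ whenever $Z$ is an infinitesimal gauge transformation.

Put $f_y=\delta W[\chi_yZ^\sharp]$, so that $\delta W[Z]=\int f_y\,dy$. Periodizing the compactly supported variation $\chi_yZ^\sharp$ and using the Euler–Lagrange equations gives $\int f_y=0$. By (7.1), Lemma 7.1 and (Q3), for every $p$,
$$\int(1+|z-y|)^p|f_y(z)|\,dz\le o(1)\,\|Z^\sharp\|_{C^1(B_1(y))},$$
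where the norm uses covariant derivatives. Define
$$J_\omega[Z](x)=-\iint\!\int_0^1(z-y)\,\varrho\big(x-y-s(z-y)\big)f_y(z)\,ds\,dz\,dy .$$
Since $\int f_y=0$,
$$\operatorname{div}J_\omega[Z]=\varrho*\delta W[Z]. \tag{7.2}$$

The construction commutes with rigid motions and gauge transformations, and $J_\omega$ annihilates infinitesimal gauge transformations. The Fourier transform of $J_\omega[Z]$ is supported in $|k|\le1/2$. In the radial gauge at $x$,
$$Z=O_x(t)\quad\Longrightarrow\quad J_\omega[Z]=o(1)\,O_x(t). \tag{7.3}$$

*Step 2: the current annihilates infinitesimal rigid motions.* Pullback along a vector field $X$, with parallel transport, has generator
$$Z_X=\big(X\cdot\nabla_{A_*}v_*,\ (\operatorname{curl}A_*)X^\perp\big).$$
We work at $\omega$ itself. If $X$ is constant, then $J_\omega[Z_X]$ is periodic. Its spectrum lies in $|k|\le1/2$, so it is a constant $MX$, where $M$ is a real $2\times2$ matrix. By sixfold symmetry, $M$ is multiplication by a complex number.

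If $X$ is affine, translation by a period changes $X$ by a constant field. So $J_\omega[Z_X]-MX$ is periodic, and hence constant. For $X=x$ and $X=x^\perp$, this constant vanishes by sixfold symmetry.

Along the flows of these two fields, $\varrho*W$ is the constant function $E$. The energy is invariant under rotations and stationary under dilations. Thus (7.2) gives
$$\operatorname{div}(Mx)=\operatorname{div}(Mx^\perp)=0,$$
and so $M=0$. Consequently $J_\omega[Z_X]=0$ for every Killing field $X$.

*Step 3: changing the reference lattice.* Put $\mathcal J(y)=J_{\omega^y}[Z^y](y)$. This is a bounded periodic vector field. We claim that
$$\big|J_{\omega^x}[Z^x](y)-\mathcal J(y)\big|\le o(1)\,D(x)^2(1+|x-y|)^C. \tag{7.4}$$
Let $t=D(x)(1+|x-y|)^p$ with $p$ large and fixed. If $t$ exceeds a small constant, (7.4) follows from (7.3). So assume that $t$ is small.

Write $U=(v,A)$ and $\omega^x=(v_*,A_*)$ in the radial gauge at $x$. Transport $\omega^x$ along the field $X$ of Lemma 6.1. The result is a representative
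$$\omega'=\omega^x+Z_X+O_x(t^2)$$
of the lattice $\omega^y$. The gauge transformation taking $\omega^y$ to $\omega'$ has polynomially bounded derivatives. It takes $\omega^y+Z^y$ to a representative $U'=\omega'+Z'$ of $U$, with $Z'=O_x(t)$. By covariance, $\mathcal J(y)=J_{\omega'}[Z'](y)$.

Now $U'=(e^{i\phi}v,A+\nabla\phi)$ for some $\phi$, and $U'-U=O_x(t)$. Thus $\nabla\phi=O_x(t)$. Since $|v|\ge c$ somewhere in $B_1(x)$, we have $\phi=O_x(t)$ after subtracting a multiple of $2\pi$. Consequently
$$Z'=Z^x-Z_X+(i\phi v_*,\nabla\phi)+O_x(t^2).$$
By Steps 1 and 2,
$$J_{\omega^x}[Z']=J_{\omega^x}[Z^x]+o(1)\,O_x(t^2).$$

Finally, $J_{\omega'}[Z']$ is obtained by transporting $Z'$ back along $X$, applying $J_{\omega^x}$, and transporting the result forward. The first transport changes $Z'$ by $O_x(t^2)$. By (7.3), the last changes the current by $o(1)O_x(t^2)$. This proves (7.4).

*Step 4.* By (7.2) and (7.4),
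$$\mathcal F(x)=\int\nabla\varrho(x-y)\cdot J_{\omega^x}[Z^x](y)\,dy=\operatorname{div}(\varrho*\mathcal J)(x)+o(1)D(x)^2 .$$
The divergence has mean zero. ∎

## 8. Proofs of Theorems 1 and 2

Expand (5.2) around $\omega^x$. The difference $[W]_x$ equals
$$\frac{|[\eta]_x|^2}\varepsilon+\frac{[\zeta]_x^2}{\varepsilon m}+|[\Xi]_x|^2+2\operatorname{Re}\big(\overline{[R_1]_x}\,[\eta]_x\big)+2[R_0]_x[\zeta]_x$$
plus the right side of (7.1) with every $\delta Q$ replaced by $[Q]_x$.

Convolve with $\varrho_2$ and evaluate at $x$. By (6.1), the two mixed terms are absorbed by half of the first two terms, at a cost of $C\varepsilon D(x)^2$. By (6.1) and Lemma 7.1, replacing $[Q]_x$ by $\delta Q[Z^x]$ in the remaining terms costs $o(1)D(x)^2$. Since $\varrho_2*W(\omega^x)\equiv E(\omega)$, we obtain
$$\varrho_2*W(U)(x)\ge E(\omega)+\Theta(x)+\mathcal F(x)-o(1)D(x)^2 .$$
Average in $x$, and apply Propositions 6.2 and 7.2. For all $\varepsilon\le\varepsilon_0(C_0)$,
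$$E_{\varepsilon,m}(U)-E_{\varepsilon,m}(\omega)\ge c\langle D^2\rangle-C|m-m'|^2 . \tag{8.1}$$

**Proof of Theorem 1.** Take $C_0=(\kappa_0^2/2-1/4)^{-1}$, and choose $\delta$ so that $\varepsilon\le\varepsilon_0$. Let $V$ be any periodic configuration. Replace its period lattice by a sublattice with no nonzero vector shorter than $1/\varepsilon$, and let $U$ be a minimizer on the larger torus. Lemma 4.2 and (8.1), with $m'=m$, give
$$E(V)\ge E(U)\ge E(\omega).$$
If $E(V)=E(\omega)$, we may take $U=V$. Then $D(x)=0$ for some $x$, so $Z^x=0$ by Lemma 6.1. Thus $V$ is gauge equivalent to a rigid motion of $\omega$. ∎

**Proof of Theorem 2.** Take $C_0=1$ and fix $\varepsilon\le\varepsilon_0$. Along a sequence $m\to0$, the lattices $\omega_m$ of Lemma 4.1 converge smoothly on compact sets to a configuration $\omega_0$. Since $\langle\zeta_*^2\rangle\le C\varepsilon m$, the limit has $b\equiv0$. It inherits the symmetries of $\omega_m$ and is $C^1$-close to $\psi_\triangle$ on a cell. So it is a triangular vortex lattice for $E_{\varepsilon,0}$, and
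$$E_{\varepsilon,0}(\omega_0)\le\liminf_{m\to0}E_{\varepsilon,m}(\omega_m).$$

Let $U$ minimize $E_{\varepsilon,0}$ on a large torus, as above. Then $E_{\varepsilon,m}(U)\to E_{\varepsilon,0}(U)$. Applying (8.1) with $m'=0$ gives
$$E_{\varepsilon,0}(U)-E_{\varepsilon,0}(\omega_0)\ge c\limsup_{m\to0}\langle D^2\rangle .$$
This proves minimality. If equality holds, then $D\to0$ everywhere, because its values on a fixed torus are comparable. By Lemma 6.1, $U$ is a local limit of rigid motions of the $\omega_m$. It is therefore a rigid motion of $\omega_0$, up to gauge. ∎

**Corollary.** *Let $\kappa$ and $h$ be as in Theorem 1, and put $G_*=G(u_*,A_*)$.*

1. *On a square of side $L$, with no boundary conditions, the minimum of the total Ginzburg–Landau energy is $G_*L^2+O(L)$.*
2. *On a three-dimensional torus $(\mathbb R^2/\Gamma)\times(\mathbb R/l\mathbb Z)$, in the applied field $he_3$, the energy per unit volume is at least $G_*$. Equality holds only for the triangular lattice of straight vortex lines.*

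**Proof.** (1) Restricting the lattice to the square gives the upper bound. For the lower bound, take a minimizer, which satisfies $|u|\le1$. Cut off $u$ so that it vanishes in a boundary strip of width one. After an integration by parts, this costs $O(L)$.

In the strip, add a constant field of total flux less than $2\pi$ in modulus, so that the total flux lies in $2\pi\mathbb Z$. Choosing its sign to make the cross term nonpositive, this costs $O(1)$. Identifying opposite sides gives a periodic configuration, and Theorem 1 applies.

(2) Apply Theorem 1 on each horizontal slice. The remaining terms are the squares of $(\partial_3-iA_3)u$ and of the horizontal field. In the case of equality they vanish, so in the gauge $A_3=0$ the lifted configuration is independent of $x_3$. ∎

**Scope.** The constant $\delta$ comes from compactness arguments and is not explicit. The theorems do not cover fields far below $H_{c2}$, or curved films, for which the effective field of [1] is not constant.
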